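\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\blacksquare$\bigskip}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{The complexity of scheduling with uncertain inputs
\\
(independent bandits are PSPACE-hard)}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
One machine is shared by independent jobs whose prospects become known only as they run. This is the preemptive scheduling task of Feige and Tennenholtz with a richer form of uncertainty. It is also the multi-armed bandit problem. We ask whether maximum welfare can be computed or approached, and prove the following.

\begin{enumerate}

\item The finite horizon Bayesian multi-armed bandit problem, with independent arms and explicitly given priors, is PSPACE-complete. So is the finite horizon problem for explicitly given Markov chains, even with martingale rewards.

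\item If jobs have internal choices (they are {\em bandit superprocesses}), then maximum welfare is PSPACE-hard to approximate within some constant factor. This remains true if the scheduler gets a small constant fraction of extra time. It also holds with geometric discounting in place of a deadline, a setting in which jobs without choices are scheduled optimally by the Gittins index.

\item If a job reveals nothing except that it has finished, as in the model of Feige and Tennenholtz, then preemptive scheduling has a polynomial time approximation scheme.

\end{enumerate}

The second result rests on the fact that two independent jobs, which interact only by competing for the machine, can jointly act as the verifier of an interactive proof in which the scheduler is the prover.
\end{abstract}

\newpage

\section{Introduction}

A mechanism is usually judged against the best outcome that could be reached if all players were honest. This paper concerns that benchmark when the players are uncertain about their own inputs. Our starting point is the task studied by Feige and Tennenholtz~\cite{FT}. Each player owns a job of random length, one machine is available for $D$ steps, and welfare is the expected number of jobs that finish. They show that strategic players who are only slightly uncertain can force a large loss of welfare, and that the loss disappears if reports are honest. The latter statement takes for granted a scheduler that knows what to do with honest reports.

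In~\cite{FT}, running a job teaches the scheduler only whether it has finished. Often it teaches more. A computation prints intermediate results, and a clinical trial accumulates outcomes. A job may also reach a point at which one of several ways of continuing must be selected. With these features the task becomes the finite horizon multi-armed bandit problem, which goes back to the 1950s~\cite{BJK,Bellman}, or its extension to superprocesses~\cite{Whittle}. Constant factor approximations are known~\cite{GM,GKMR,Ma}. To our knowledge, neither problem was known to be PSPACE-hard, and an approximation scheme had not been ruled out for either.

It is useful to see why hardness is not evident. The jobs are independent. A job cannot read the state of another job, and it is frozen while it is not running. So one job affects another only by taking up time. Under geometric discounting this interaction is so weak that, for jobs without choices, the optimal schedule can be found by examining each job separately~\cite{Gittins}. The PSPACE-hardness theorem of Papadimitriou and Tsitsiklis~\cite{PT} concerns {\em restless} bandits, in which jobs change state also when they are not running.

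We show that competition for time is enough. Suppose that two jobs each hold a string, and that welfare is noticeably higher when the strings are equal. Then a good scheduler will copy information faithfully from one job to the other. Some jobs can thus serve as memory cells for another job, and the scheduler is led to play a PSPACE-hard game on their behalf. The difficulty is that if small changes in running time are not to matter, then competition for time can compare only strings of constant length. We overcome it by having the two jobs shorten their strings repeatedly with the help of the scheduler, in a way that is sound for every order in which the scheduler may run them.

\subsection{The underlying model}

At each time $t=1,2,\ldots$ the scheduler runs one job for one step, or leaves the machine idle. Preemption is free. The scheduler knows the description of every job and everything that has been observed so far. Different jobs use independent randomness, and a job changes only when it is run. We consider four kinds of jobs.

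{\bf Silent job.} Job $i$ has a value $v_i\ge 0$, collected when it finishes, and a random length $\ell_i\ge 1$. The input lists $f_i(t)=\Pr[\ell_i\le t]$ for $t\le D$. The case $v_i=1$ is the model of~\cite{FT}.

{\bf Bayesian job.} The input is a list of distributions, each with finite support in $[0,1]$, and a prior over the list. One distribution is drawn from the prior and kept hidden. Each step of the job yields an independent sample from it, which is observed and collected as a reward.

{\bf Markov job.} The input is a finite Markov chain with a start state and a reward in $[0,1]$ for each state. A step collects the reward of the current state and makes one transition, which is observed. The job has {\em martingale rewards} if the reward of each state equals the expected reward of its successor.

{\bf Controlled job.} This is a Markov job with several actions in each state. The scheduler selects an action whenever it runs the job, and the reward and the transition probabilities depend on the action. A collection of controlled jobs is known as a bandit superprocess.

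All numbers are rational, and all states and transitions are listed explicitly. There are two objectives.

{\bf Deadline.} Welfare is the expected reward collected in steps $1,\ldots,D$. Its maximum is denoted by $\opt(D)$. The deadline is written in unary, so hardness will not come from large numbers.

{\bf Discounting.} The reward of step $t$ is multiplied by $\beta^{t-1}$ for a given $\beta<1$, and there is no deadline. The maximum welfare is denoted by $\opt_\beta$.

\subsection{Main results for jobs without choices}

Our first result determines the complexity of the classical finite horizon problem.

\begin{thm}
\label{thm:bayes}
Given Bayesian jobs, a deadline $D$ and a number $g$, deciding whether $\opt(D)\ge g$ is PSPACE-complete. The same holds for Markov jobs, even with martingale rewards. In both cases $\opt(D)$ has no fully polynomial time approximation scheme unless $\mathrm{P}=\mathrm{PSPACE}$.
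\end{thm}

In our instances every reward distribution has at most six values. We do not know whether the theorem holds for rewards in $\{0,1\}$.

For silent jobs, every fixed accuracy can be reached. The following theorem is proved in the appendix.

\begin{thm}
\label{thm:silent}
For every fixed $\epsilon>0$ there is a randomized polynomial time scheduler for silent jobs that respects the deadline $D$ and has welfare at least $(1-\epsilon)\opt(D)$.
\end{thm}

Here $\opt(D)$ is the optimum with preemption. In~\cite{FT} it is approximated within a factor of~3 for identical jobs, and~\cite{Ma} guarantees a $4/27$ fraction of it in general.

\subsection{Main results for jobs with choices}

The $4/27$ guarantee of~\cite{Ma} applies also to controlled jobs. Our main result is that for these jobs a constant loss cannot be avoided.

\begin{thm}
\label{thm:deadline}
There is a constant $\epsilon>0$ for which the following is PSPACE-hard. Given controlled jobs, a deadline $D$ and a number $g\ge 1/2$, distinguish between
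\[
\opt(D)\ge g \qquad\mbox{and}\qquad \opt(\lfloor(1+\epsilon)D\rfloor)\le(1-\epsilon)g .
\]
This holds even if welfare is the expected number of jobs that finish.
\end{thm}

The extra time in the second case is significant. For stochastic knapsack, where a job is never resumed, extra time $\epsilon D$ allows one to obtain a $1-\epsilon$ fraction of the optimum in polynomial time, even with cancellations and with rewards that are correlated with lengths~\cite{BGK,LY}. Theorem~\ref{thm:deadline} rules out such a result for superprocesses. In fact, the deadline itself is not needed.

\begin{thm}
\label{thm:discount}
There is a constant $\epsilon>0$ for which the following is PSPACE-hard. Given controlled jobs, a discount factor $\beta$ and a number $g\ge 1/2$, distinguish between $\opt_\beta\ge g$ and $\opt_\beta\le(1-\epsilon)g$. This holds even if $1/(1-\beta)$ is bounded by a polynomial in the input size.
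\end{thm}

Whittle~\cite{Whittle} gave a condition under which the index theorem extends to controlled jobs. Theorem~\ref{thm:discount} shows that without some such condition, no efficient rule of any form comes arbitrarily close to the optimum.

\begin{corollary}
\label{cor:mechanism}
Unless $\mathrm{BPP}=\mathrm{PSPACE}$, there is an $\epsilon>0$ such that no randomized polynomial time mechanism for controlled jobs guarantees a $1-\epsilon$ fraction of the maximum welfare, under either objective. This holds even if payments are allowed and all reports are honest.
\end{corollary}

Indeed, by simulating such a mechanism polynomially many times one could estimate its welfare, and so distinguish between the two cases above.

The constant $\epsilon$ that our proof gives is very small. We also leave open whether Bayesian jobs and Markov jobs have a polynomial time approximation scheme.

\subsection{Related work}

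The closest hardness results that we know are PSPACE-hardness for restless bandits~\cite{PT}, PSPACE-hardness for variants of stochastic knapsack with sizes written in binary~\cite{DGV}, and NP-hardness for budgeted learning~\cite{MLG} and for Pandora's box with nonobligatory inspection~\cite{FLL}. Our reductions start from the theorem of Condon, Feigenbaum, Lund and Shor on stochastic satisfiability~\cite{CFLS}, which was used in a similar role for online matching in~\cite{PPSW}. The appendix says more about earlier work and about the origins of our tools.

\section{Proofs -- jobs without choices}

A {\em stochastic formula} has Boolean variables $x_1,\ldots,x_n$, each marked as {\em chosen} or {\em random}, and $m$ clauses of three literals each. The variables are set in order. A random variable is set by a fair coin, and a chosen variable is set by a player who sees all earlier values. Let $\val$ be the maximum expected number of satisfied clauses. We may assume that every variable occurs in some clause.

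\begin{thm}[Condon, Feigenbaum, Lund and Shor~\cite{CFLS}]
\label{thm:cfls}
There is a constant $\epsilon_0>0$ such that, given a stochastic formula and a number $g_0$, it is PSPACE-hard to distinguish between $\val\ge g_0$ and $\val\le g_0-\epsilon_0 m$.
\end{thm}

We approach Theorem~\ref{thm:bayes} through a simpler game, in which rewards may depend on the time. We then show that uncertainty about the jobs can imitate this dependence.

The {\em timetable game} has $D=n+m+1$ steps. For a chosen variable there are two jobs, with {\em colors} 0 and 1. For a random variable there is one job, whose color is a fair coin that is seen when the job is first run. Let $i(j)$ be the index of the variable of job $j$, and let $P_j(b)$ be the probability that $j$ has color $b$. Put $\chi_{j,b}(t)=1$ if $t=n+c$ and clause number $c$ is satisfied by setting $x_{i(j)}=b$. Otherwise put $\chi_{j,b}(t)=0$. Define
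\[
e_i(t)=4m\left[\left(n+\tfrac12-t\right)^2-(t-i)^2\right].
\]
Let $\Lambda(t)$ be a nonnegative function, to be fixed below. Running job $j$ of color $b$ at time $t$ pays $\Lambda(t)+\chi_{j,b}(t)$. If this is the first step of $j$, it pays $e_{i(j)}(t)$ in addition. Idling pays nothing.

\begin{proposition}
\label{pro:timetable}
The value of the timetable game is $\Gamma+\val$, where
\[
\Gamma=\sum_{t=1}^{D}\Lambda(t)+\sum_{t=1}^{n}e_t(t).
\]
\end{proposition}

\begin{proof}
Call step $t\le n$ {\em regular} if it is the first step of a job of $x_t$. Call step $t>n$ regular if it is not the first step of any job. Ignoring the terms $\chi$, a regular step $t$ pays at most the contribution of $t$ to $\Gamma$. An irregular step pays at least $m$ less than this contribution. Indeed, for $t\le n$ we have $e_t(t)\ge m$, and $e_i(t)\le e_t(t)-4m$ for $i\ne t$. For $t>n$ we have $e_i(t)\le-3m$ for all $i$.

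The terms $\chi$ add up to at most $m$, so a play with an irregular step earns at most $\Gamma$. In any other play, the colors of the first $n$ jobs form an assignment that is produced by the rules of the stochastic formula. Only these jobs are run later, so the play earns at most $\Gamma$ plus the number of satisfied clauses. This gives the upper bound.

To attain it, follow an optimal strategy for the formula in the first $n$ steps. In each later step run a job that was run before, selecting at time $n+c$ one that satisfies clause $c$ if possible.
\end{proof}

We next write the payments as nonnegative combinations of a few basic functions. First, $e_i$ is linear in $t$:
\begin{equation}
\label{eq:line}
e_i(t)=\alpha_i\,(D-t+1)-\alpha_i' ,
\end{equation}
where $\alpha_i=8m(n+\frac12-i)$ and $\alpha_i'=4m(n+\frac12-i)(2D+\frac32-n-i)$ are positive. Second, for $0\le d\le D-1$ let
\[
h_d(t)=\sum_{s=0}^{D-t-1}\max(s,d),
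\qquad\mbox{and fix}\qquad
\Lambda(t)=4\sum_{d=0}^{D-1}h_d(t).
\]

\begin{proposition}
\label{pro:basis}
One can compute numbers $c_{j,b,d}\in[0,8]$ such that $\sum_d c_{j,b,d}\,h_d(t)=\Lambda(t)+\chi_{j,b}(t)$ for all $1\le t\le D$.
\end{proposition}

\begin{proof}
Write $\chi=\chi_{j,b}$, and put $\phi(s)=\chi(D-s-1)-\chi(D-s)\in[-1,1]$ for $0\le s\le D-1$. Since $\chi(D)=0$, we have $\chi=\sum_d c_dh_d$ provided that $\phi(s)=\sum_d c_d\max(s,d)$ for all these $s$. In terms of the sums $C_s=c_0+\cdots+c_s$, this system is equivalent to
\[
C_s=\phi(s+1)-\phi(s)\quad(0\le s\le D-2),\qquad C_{D-1}=\phi(D-1)/(D-1).
\]
Its solution has $|C_s|\le2$, and hence $|c_d|\le4$. Take $c_{j,b,d}=c_d+4$.
\end{proof}

We now prove Theorem~\ref{thm:bayes}. The idea is that each step has a tiny chance of revealing that the job deserves further study. Further study is costly, and pays off only if enough time remains. This makes the worth of the step depend on the time, according to one of the functions $h_d$.

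\bigskip

\begin{proof} {\bf [Of Theorem~\ref{thm:bayes}.]}
Both problems are in PSPACE. The optimum is computed by a recursion of depth $D$ over histories, and if each continuation value is weighted by the probability of its history, all numbers have polynomially many bits.

For hardness, we first use an auxiliary model. Each job has a hidden {\em type}. The type determines a payoff $\theta$ per step, which is not observed, and a distribution from which each step emits an independent {\em signal}, which is observed. Let $\kappa$ be a sufficiently small inverse polynomial in $D$, and let $\eta=\kappa^3$. We write $O^*(x)$ for a quantity whose absolute value is at most $x$ times a fixed polynomial in $D$.

Job $j$ of the timetable game gets the following types, where $b\in\{0,1\}$, $0\le d\le D-1$ and $\sigma,\sigma'\in\{-1,1\}$.

\begin{itemize}

\item The {\em good} type has prior probability $\eta\kappa^2\alpha_{i(j)}$ and $\theta=1$. It always emits ``good''.

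\item The {\em bad} type has prior probability $\eta\kappa^2\alpha'_{i(j)}$ and $\theta=-1$. It always emits ``bad''.

\item The {\em split} type $(b,d,\sigma,\sigma')$ has prior probability $\eta P_j(b)c_{j,b,d}/4$ and $\theta=\sigma\sigma'-\kappa d/2$. It emits $(d,\mbox{left},\sigma)$ with probability $\kappa$, emits $(d,\mbox{right},\sigma')$ with probability $\kappa$, and otherwise emits $b$.

\item The {\em balancing} type $(b,d)$ has prior probability $\eta P_j(b)c_{j,b,d}$ and $\theta=\kappa d/2$. It emits $(d,\mbox{balance})$ with probability $2\kappa$, and otherwise emits $b$.

\item The {\em plain} type $b$ has $\theta=0$ and always emits $b$. The two plain types share the remaining probability in the proportions $P_j(b)$.

\end{itemize}

We add one job that always has $\theta=0$, and running it stands for idling. A signal other than a color is called an {\em alarm}. Let $\opt'$ be the maximum expected payoff in $D$ steps.

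{\em After an alarm.} Consider what can be earned from the job that raised the alarm, if $r$ steps remain. This is $r$ after ``good'', it is 0 after ``bad'', and it is $\kappa dr/2$ after $(d,\mbox{balance})$.

After a first left or right alarm, the product $\sigma\sigma'$ is still uniform. Each further step has expected payoff $-\kappa d/2$, and reveals the product with probability $\kappa$. Once the product is known, the job should be run to the end if it is $1$, and abandoned otherwise. So an exploratory step that is followed by $s$ more time steps contributes $\kappa(s-d)/2+O^*(\kappa^2)$. The best total is therefore
\[
V_d(r)=\frac{\kappa}{2}\sum_{s=0}^{r-1}\max(s-d,0)+O^*(\kappa^2).
\]

{\em Before an alarm.} If all jobs are plain, the payoff is 0. The probability that two jobs are not plain is $O^*(\eta^2)$. Hence, up to an error of $O^*(\eta^2)$, the expected payoff of a scheduler is
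\[
\sum_j\ \sum_{\tau\ \mathrm{not\ plain}}\Pr[\mbox{$j$ has type $\tau$}]\cdot
\E[\mbox{payoff from $j$}\mid\mbox{$j$ has type $\tau$, all others are plain}].
\]
Until the first alarm the scheduler sees only colors, so its behavior defines a strategy in the timetable game. Fix this strategy, and maximize the displayed sum over the behavior after the alarm. The result is the expectation, over plays of the timetable game, of a sum with one term for each step. If job $j$ of color $b$ is run at time $t=D-r$ after $k$ earlier steps of $j$, then the term is
\[
\eta(1-2\kappa)^k\sum_d c_{j,b,d}\cdot2\kappa\left(V_d(r)+\frac{\kappa dr}{2}\right)
\ +\ \mathbf{1}[k=0]\cdot\eta\kappa^2\left(\alpha_{i(j)}(r+1)-\alpha'_{i(j)}\right).
\]
Here $(1-2\kappa)^k$ is the probability that a split or balancing type has raised no alarm so far. The immediate payoffs of these types do not appear, because on average they are $-\kappa d/2$ and $\kappa d/2$, and they cancel exactly.

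Now $2\kappa(V_d(r)+\kappa dr/2)=\kappa^2h_d(t)+O^*(\kappa^3)$. By Proposition~\ref{pro:basis} and~(\ref{eq:line}), the term above is $\eta\kappa^2$ times the payment in the timetable game, plus $O^*(\eta\kappa^3)$. Since $\eta=\kappa^3$, Proposition~\ref{pro:timetable} gives
\begin{equation}
\label{eq:signal}
\opt'=\kappa^5\left(\Gamma+\val+O^*(\kappa)\right).
\end{equation}

{\em Markov jobs.} The posterior over the types of a job is determined by the number of its steps and by the set of distinct signals that it has emitted. This set has at most three elements. Take these data as the state, and make the states reached after $D$ steps absorbing. There are polynomially many states. Since $|\theta|\le2$, the reward $\frac12+\frac14\E[\theta\mid\mbox{state}]$ lies in $[0,1]$, and it is a martingale. The resulting Markov jobs have $\opt(D)=D/2+\opt'/4$.

{\em Bayesian jobs.} Encode the signals by distinct numbers in $[0,1]$, and let $\zeta=\kappa^6$. Let a step of a given type yield the reward $(Y+\zeta^2S)/2$. Here $S$ is the code of the signal, and $Y$ is an independent bit with mean $\frac12+\zeta\theta$. Observing the reward amounts to observing $S$ and $Y$. Whatever the types are, the bits $Y$ of all $D$ steps can be coupled with fair coins so that they agree except with probability $2\zeta D$. Hence seeing them increases the expected sum of the payoffs $\theta$ by only $O^*(\zeta)$. It follows that $\opt(D)=D/4+\zeta\,\opt'/2+O^*(\zeta^2)$.

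In both cases, by~(\ref{eq:signal}), knowing $\opt(D)$ up to an inverse polynomial additive error determines $\val$ up to $\epsilon_0/4$. As $\opt(D)\le D$, all claims follow from Theorem~\ref{thm:cfls}.
\end{proof}

\section{Proofs -- jobs with choices}

The reduction above has a vanishing gap, since the rewards that encode the formula are tiny compared with the total. A constant gap needs a different construction. It has three parts: a way for two jobs to shorten their strings, a way to reward equality of short strings, and a use of these to make jobs act as memory.

\subsection{Comparing two strings}

Let $q=2^{64}$. In the next proposition, a {\em process} is a controlled job without rewards that has one start state for each possible input.

\begin{proposition}
\label{pro:compare}
For every $k$ one can construct, in time $2^{O(k)}$, two processes $L$ and $R$. Each takes a string of $k$ bits as input and halts after $O(k)$ steps with a label in $\{1,\ldots,q\}$. They have the following properties.
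\begin{enumerate}
\item If the inputs are equal, a scheduler can ensure that the labels are equal.
\item Condition on any history in which $R$ has not yet made a step. For every scheduler, the probability that the inputs differ and the processes halt with equal labels is at most $1/32$. This holds even if the input of $L$ is selected later, depending on what $R$ has done.
\end{enumerate}
\end{proposition}

\begin{proof}
Each process holds a string and shortens it in rounds. When the length is at most 64, the process halts, and its label encodes the string.

Consider a round that starts with length $k>64$. Let $F$ be a field with $2^w$ elements, where $w=\lceil2\log_2k\rceil$. For a string $y$ let $p_y(X)=\sum_{i=1}^{k}y_iX^i$. This polynomial has no constant term. In this round each process makes two steps.
\begin{itemize}
\item Process $L$ holds $y$. In its first step it draws $e\in F$ uniformly. In its second step the scheduler selects $r\in F$. Its new string is $(r,\ e+p_y(r))$.
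\item Process $R$ holds $y'$. In its first step the scheduler selects $e'\in F$. In its second step it draws $r'\in F$ uniformly. Its new string is $(r',\ e'+p_{y'}(r'))$.
\end{itemize}
The new length is $2w\le4\log_2k+2\le k/2$. The bounds on the size and on the number of steps follow. For item (1), the scheduler copies $e$ to $e'$ and then $r'$ to $r$ in every round.

For item (2), say that a round {\em fails} if both of its draws take place, $y\ne y'$, and
\[
e+p_y(r')=e'+p_{y'}(r').
\]
If the inputs differ and the labels are equal, then some round turns different strings into equal ones, and that round fails.

The scheduler may run one process far ahead of the other. Nevertheless, when the later of the two draws of a round is made, the values $y,y',e'$ and the other draw are already fixed. If the later draw is $e$, the equation holds with probability $1/|F|$. If it is $r'$ and $y\ne y'$, then a nonzero polynomial of degree at most $k$ must vanish at $r'$, which has probability at most $k/|F|$. The later draw is not part of the history on which we conditioned, because $R$ had made no step. So the round fails with probability at most $1/k$. The lengths exceed 64 and at least halve in each round, so these bounds sum to at most $1/32$.
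\end{proof}

\subsection{The jobs}

Fix a stochastic formula. We make a list of $M=n+3m$ {\em queries}, where query $s$ concerns a variable $x_{v(s)}$ and has a weight $\omega_s$. For $s\le n$ we have $v(s)=s$, and $\omega_s$ is the number of occurrences of $x_s$ in the formula. The remaining queries come in consecutive triples, one for each clause. They concern the variables of that clause and have weight~1. The total weight is $6m$.

Let $\rho>0$ be a small constant, and put $p=\rho/(6m)$. There are $n+1$ jobs.

{\bf The referee.} This job goes through the queries in order. The step that takes it to query $s$ produces two bits, $b_s$ and $z_s$. The bit $z_s$ is a fresh fair coin. The bit $b_s$ is another fresh fair coin if $s\le n$ and $x_s$ is random. Otherwise $b_s$ is selected by the scheduler, as the action of that step. The referee remembers the current query, its two bits, and the earlier bits $b$ of the current triple. It also counts the clauses that are satisfied by the three bits $b$ of their own triples.

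When the referee is at query $s$, the scheduler may move it to the next query. Alternatively, it may turn the referee into process $L$ with input $(s,b_s,z_s)$, in which case the referee eventually gets the label of $L$. At query $M$ the scheduler may also {\em close} the referee, which gives it the label~0. Let $J$ be the final count if the referee is closed, and let $J=0$ otherwise.

{\bf The cells.} There is a cell for each variable $x_i$. In its first step the scheduler selects a bit $a_i$, which the cell stores permanently. The cell then goes in order through the queries $s$ with $v(s)=i$. The step for query $s$ is called the {\em test} of $s$, and its action is a bit $z'_s$. With probability $p\,\omega_s$ the cell {\em wakes}: it turns into process $R$ with input $(s,a_i,z'_s)$, and eventually gets the label of $R$. Otherwise it moves to its next query. After its last query it is useless.

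The inputs of $L$ and $R$ have $O(\log m)$ bits, so all jobs have polynomial size.

{\bf The endgame.} A job earns rewards only after it has a label. We shall design these rewards, for each objective, so that the following hold. Here $A$, $B$ and $\gamma>0$ are constants independent of $\rho$, with $1/2\le A\le B-\gamma$ and $B\le2$. We put $\mu=\gamma p/4$. A closed referee offers a {\em bonus} $\mu J$ in addition to its other rewards. Let $U$ be a sufficiently large even number, polynomial in $m$.

\begin{enumerate}
\item[(E1)] In every play, each job earns at most $A$, not counting the bonus.
\item[(E2)] In every play, the referee and any one cell together earn at most $B$, not counting the bonus. They earn at most $B-\gamma$ unless they get equal labels.
\item[(E3)] If the referee is closed by time $U/2$, the scheduler can earn $A+\mu J-O(\rho^2)$. If the referee and a cell have equal labels by time $U/2$, it can earn $B-O(\rho^2)$.
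\end{enumerate}

Constants in the notation $O(\cdot)$ depend neither on $\rho$ nor on the formula.

\begin{proposition}
\label{pro:main}
Under {\rm (E1)--(E3)}, the maximum welfare is
\[
A+\rho(B-A)+\frac{\gamma\rho}{24}\cdot\frac{\val}{m}\ \pm\ O(\rho^2).
\]
The upper bound uses only {\rm (E1)} and {\rm (E2)}.
\end{proposition}

\begin{proof}
Note that $\mu m=\gamma\rho/24$. Toss in advance one waking coin for each query. Their success probabilities sum to $\rho$.

{\em Lower bound.} For $s=1,\ldots,M$, move the referee to query $s$ and then test $s$ with $z'_s=z_s$. Select $b_1,\ldots,b_n$ by an optimal strategy for the formula, store $a_i=b_i$ just before testing query $i$, and select $b_s=b_{v(s)}$ for $s>n$. If a cell wakes at query $s$, turn the referee into $L$. The two inputs are equal, so equal labels can be ensured. If no cell wakes, close the referee.

All this takes at most $U/2$ steps. Some cell wakes with probability between $\rho-\rho^2$ and $\rho$. Given that none wakes, $J$ has expectation $\val$. The bound follows from (E3).

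{\em Upper bound.} Fix a scheduler, which we may take to be deterministic. Let $N$ be the number of cells that wake. Say that a {\em match} occurs if the first cell to wake gets the same label as the referee. By (E1) and (E2), the total reward is at most
\begin{equation}
\label{eq:pathwise}
A+\mu J+(B-\gamma-A)\,\mathbf{1}[N\ge1]+\gamma\,\mathbf{1}[\mbox{match}]+A\max(N-1,0).
\end{equation}
We have $\Pr[N\ge1]\le\rho$. Counting pairs of successful waking coins gives $\E\max(N-1,0)\le\rho^2$.

Define the {\em quiet play} by replacing all waking coins with failures. It agrees with the real play until the first cell wakes. Let $J_0$ be the value of $J$ in the quiet play. Then
\begin{equation}
\label{eq:quiet}
\mu\E J\le\mu\E J_0+\mu m\rho=\mu\E J_0+O(\rho^2).
\end{equation}
Call query $s$ {\em sound} if in the quiet play it is tested, the last query that the referee has reached at that moment is $s$, and $(a_{v(s)},z'_s)=(b_s,z_s)$. Let $W$ be the total weight of the queries that are not sound. We show that $W$ limits both the probability of a match and the gain from lying to the referee.

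Suppose that the first cell wakes at a query $s$ that is not sound, and condition on the history so far. If the referee has not reached $s$, then $z_s$ has not been drawn. In that case $L$ gets the same input as $R$ with probability at most $1/2$. If the referee has reached $s$, then it has either moved to a later query or holds different bits, and $L$ cannot get the same input. By item (2) of Proposition~\ref{pro:compare}, a match has conditional probability at most $1/2+1/32\le3/4$. A query that is not tested in the quiet play cannot be the first to wake a cell. The waking coin of $s$ is independent of the quiet play, and so
\begin{equation}
\label{eq:match}
\Pr[\mbox{match}]\le\sum_sp\,\omega_s\left(1-\tfrac14\Pr[\mbox{$s$ is not sound}]\right)=\rho-\frac p4\,\E W .
\end{equation}

In the quiet play, the bits $b_1,\ldots,b_n$ are produced in order, and those of random variables are fresh coins. If the referee stops earlier, continue setting the variables by the rules of the formula in any way. The resulting assignment satisfies at most $\val$ clauses in expectation.

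Consider a clause that is counted in $J_0$ but is not satisfied by this assignment. Its triple contains a query $s$ with $b_s\ne b_{v(s)}$. The queries $s$ and $v(s)$ cannot both be sound, since both bits would then equal $a_{v(s)}$. Charge the clause to one of these two that is not sound. No query is charged more than its weight, and hence
\begin{equation}
\label{eq:count}
\E J_0\le\val+\E W .
\end{equation}
Take expectations in~(\ref{eq:pathwise}), and substitute~(\ref{eq:quiet}), (\ref{eq:match}) and~(\ref{eq:count}). The terms with $\E W$ cancel, because $\mu=\gamma p/4$. What remains is $A+\rho(B-A)+\mu\val+O(\rho^2)$.
\end{proof}

Fix $\rho$ so small that the error in Proposition~\ref{pro:main} is at most $\gamma\rho\epsilon_0/100$. The two cases of Theorem~\ref{thm:cfls} then give maximum welfares on opposite sides of a known interval of length $\gamma\rho\epsilon_0/50$. As the welfare lies between $1/2$ and $3$, this is a constant multiplicative gap. It remains to supply the endgames.

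\subsection{The two endgames}

\begin{proof} {\bf [Of Theorem~\ref{thm:deadline}.]}
Put $Q=3q+1$ and $D=QU+U/2$. Each label determines a {\em size}. A referee with label $a\ge1$ has size $q+a$, and a referee with label 0 has size $2q+1$. A cell with label $a$ has size $2q+1-a$. A job of size $y$ needs $yU$ further steps, and pays $y/Q$ in the last of them. The bonus is added to this payment.

Take $A=(2q+1)/Q$, $B=1$ and $\gamma=1/Q$. No size exceeds $2q+1$, which gives (E1). The sizes of the referee and of a cell sum to $Q$ exactly when their labels are equal. This gives (E3).

Now let the deadline be any number smaller than $(Q+1)U$. The referee and a cell can both be paid only if their sizes sum to at most $Q$. If their labels differ, they therefore earn at most $(Q-1)/Q$ together. This gives (E2). For $\epsilon\le1/(4Q)$ we have $(1+\epsilon)D<(Q+1)U$, so the upper bound of Proposition~\ref{pro:main} applies also to the extended deadline.

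Finally, each job pays only once, and pays at most 1. Replace a payment of $u$ by a step in which the job finishes with probability $u$ and otherwise gets stuck forever. The maximum welfare is unchanged, and it now counts the jobs that finish.
\end{proof}

With discounting there is no capacity to fill exactly. Instead, we arrange that two jobs together are paid by a quadratic scoring rule.

\bigskip

\begin{proof} {\bf [Of Theorem~\ref{thm:discount}.]}
Put $\beta=1-\rho^2/U$, so that $\beta^U\ge1-\rho^2$. Each label determines a parameter in $[0,1)$. A referee with label $a\in\{0,\ldots,q\}$ has parameter $a/(q+1)$. A cell with label $a\in\{1,\ldots,q\}$ has parameter $1-a/(q+1)$.

A job with parameter $x$ pays $x-x^2/2$ in its next step, together with the bonus if there is one. It then pays $1-\beta$ in each of $d(x)$ further steps, where $d(x)$ is the largest integer with $\beta^{d(x)}\ge x$. For $x=0$ it pays $1-\beta$ forever, which takes a single state. For the other parameters, $d(x)\le\ln(q+1)/(1-\beta)$ is polynomial.

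Any $d$ steps that each pay $1-\beta$ are worth at most $1-\beta^d$ after discounting. So one job earns at most $(x-x^2/2)+(1-x)\le1$. Two jobs with parameters $x$ and $y$ earn at most
\[
\left(x-\frac{x^2}{2}\right)+\left(y-\frac{y^2}{2}\right)+(1-xy)=\frac32-\frac{(x+y-1)^2}{2}.
\]
For the referee and a cell, $x+y=1$ if the labels are equal, and $|x+y-1|\ge1/(q+1)$ otherwise. Hence (E1) and (E2) hold with $A=1$, $B=3/2$ and $\gamma=1/(2(q+1)^2)$.

For (E3), first collect the initial payments of the jobs concerned, and then run these jobs to the end. The delay of at most $U$ steps costs $O(\rho^2)$. The rounding in the definition of $d(x)$ also costs $O(\rho^2)$, because $\beta^{d(x)}<x/\beta$ for $x>0$.
\end{proof}

\appendix

\section{Related work}

We group the earlier work by subject.

{\bf Mechanisms with uncertain inputs.}
Feige and Tennenholtz~\cite{FT} work without money. Having shown that welfare cannot be well approximated in their setting, they propose fair shares as a substitute. With money, efficient mechanisms are known for players who may fail~\cite{PRST} and for players whose information evolves~\cite{BV}. These mechanisms call on a welfare maximizing allocation rule. Corollary~\ref{cor:mechanism} gives a computational reason to look for other benchmarks, and it does not depend on incentives.

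{\bf Bandits.}
For Markov jobs with martingale rewards, Guha and Munagala~\cite{GM} obtain a $\frac12-\epsilon$ fraction of the optimum. Gupta, Krishnaswamy, Molinaro and Ravi~\cite{GKMR} gave a constant factor without the martingale assumption. Ma~\cite{Ma} improved it to $4/27$ and extended it to controlled jobs. Pandora's box with nonobligatory inspection is a selection problem in which each box offers a choice of actions. It is NP-hard~\cite{FLL}, but it has an approximation scheme~\cite{FLL,BC}.

{\bf Scheduling with random lengths.}
Dean, Goemans and Vondr\'ak~\cite{DGV} initiated the study of approximation algorithms for stochastic knapsack; see~\cite{BT} for recent work. Li and Yuan~\cite{LY} obtain a $\frac12-\epsilon$ fraction of the optimum with the exact deadline when jobs may be cancelled but not resumed. Treating a few important jobs by enumeration and the others in aggregate, as we do for Theorem~\ref{thm:silent}, is a standard approach that is used in~\cite{BGK,LY}. For completion time objectives on parallel machines, \#P-hardness was shown recently in~\cite{MPUZ}.

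{\bf Verification.}
Comparing strings by evaluating polynomials at a random point is standard. Using a prover to reduce what small verifiers must exchange is a theme of distributed interactive proofs~\cite{NPY}, and our cells are in the spirit of memory checking~\cite{BEGKN}. The particular feature of our setting is that the verifiers cannot communicate or keep secrets, and that the prover decides when each of them moves. The random term $e$ in Proposition~\ref{pro:compare} and the bits $z_s$ deal with this last point.

\section{Some additional proofs}

\begin{proof} {\bf [Of Theorem~\ref{thm:silent}.]}
Assume that $1/\epsilon\ge10$ is an integer and that $\opt(D)>0$. It suffices to obtain a $1-O(\epsilon)$ fraction of the optimum. Put $w_i(t)=v_if_i(t)$.

Given a threshold $\delta$, call the $t$-th step of job $i$ {\em light} if $w_i(t)\le\delta$. Let $G(c)$ be the maximum of $\sum_i\E w_i(\tau_i)$ over independent random timeouts $\tau_i$ that allow only light steps and satisfy $\sum_i\E\min(\ell_i,\tau_i)\le c$. This is a linear program. Its value $G$ is continuous and nondecreasing, with $G(0)=0$.

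{\em Filling the remaining time.} We claim that if $c$ steps remain and at most $k$ jobs have been started, one can earn at least
\begin{equation}
\label{eq:fill}
(1-3\epsilon)G(c)-(k+\epsilon^{-3})\delta .
\end{equation}
Take optimal timeouts and discard the started jobs, which loses at most $k\delta$. Cut all timeouts down to at most $u=\lfloor\epsilon^3c\rfloor$. For $\tau_i>u$ we have
\[
w_i(\tau_i)-w_i(u)\le w_i(\tau_i)(1-f_i(u))\le\delta\Pr[\ell_i>u].
\]
So this loses at most $\delta\sum_i\Pr[\min(\ell_i,\tau_i)>u]\le\delta\epsilon^{-3}$. Keep each job with probability $1-\epsilon$, and run the kept jobs one after another. For any one job, the time used by the others has mean at most $(1-\epsilon)c$ and variance at most $uc$. By Chebyshev's inequality it exceeds $c-u$ with probability at most $2\epsilon$. This proves the claim.

{\em The algorithm.} Consider schedulers that start at most $k$ jobs, and that may stop at any time and receive $G(c)$ for the $c$ steps that remain. Their optimal value $X(\delta,k)$ is found by dynamic programming over the status of the started jobs, in polynomial time for fixed $k$. Replacing the final payment by the procedure above earns at least $(1-3\epsilon)X(\delta,k)-(k+\epsilon^{-3})\delta$. The algorithm maximizes this bound over all $k\le\epsilon^{-4/\epsilon}$ and all $\delta$ in $\{0\}\cup\{w_i(t)\}$. In the analysis we may use any $\delta\ge0$, since lowering it to the nearest such value does not change which steps are light.

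{\em Heavy steps.} Scale the values so that $\opt(D)=1$, and fix a deterministic optimal scheduler. For some $\Delta\in\{1,\epsilon^4,\ldots,\epsilon^{4(1/\epsilon-1)}\}$, the steps with $\epsilon^4\Delta<w_i(t)\le\Delta$ contribute at most $\epsilon$ to its welfare. Put $\delta=\epsilon^4\Delta$ and $k=1/(\epsilon\Delta)$. Then $(k+\epsilon^{-3})\delta\le2\epsilon$, so it suffices to show that $X(\delta,k)\ge1-O(\epsilon)$. Also, (\ref{eq:fill}) with no started jobs shows that $G(D)\le2$.

Call a step {\em heavy} if $w_i(t)>\Delta$. Let $T_i$ be the number of steps that job $i$ would get if it never finished. This is independent of $\ell_i$, and job $i$ contributes $\E w_i(T_i)$ to the welfare. Hence the expected number of jobs that take a heavy step is at most $1/\Delta$.

Stop the scheduler just before a $(k+1)$-st job takes a heavy step. This happens with probability at most $\epsilon$. The welfare still to come from any position is at most 1. Indeed, a fresh scheduler can give every unfinished job the steps that it has had and then imitate the continuation, and a job that finishes earlier only helps. So stopping loses at most $\epsilon$. For the stopped scheduler, let $H$ be the set of jobs that take a heavy step, and let $\tau$ be the number of light steps of jobs outside $H$.

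Simulate the stopped scheduler on imaginary lengths. When a job is about to take its first heavy step, give the real job all the earlier steps. If the real job survives them, identify it with the imaginary one from then on. If it finishes, its value has been collected, and the imaginary job continues alone. This starts at most $k$ real jobs and leaves at least $\tau$ steps unused. Therefore
\begin{equation}
\label{eq:simulate}
X(\delta,k)\ge\E[\mbox{reward of heavy steps}]+\E G(\tau).
\end{equation}

{\em Light steps.} Let $h_{i,t}=\Pr[\ell_i=t\mid\ell_i\ge t]$. Let $R_i$ be the sum of $v_ih_{i,t}$ over the light steps that job $i$ takes. The expected reward of light steps is $\E\sum_iR_i$. If $i\in H$ then $v_i>\Delta$, so $f_i(t)\le1/2$ for all its light steps, and $R_i\le2\delta$.

For a price $\lambda\ge0$, let $\varphi_i(t)$ be the maximum expected reward minus $\lambda$ times the time used, that further light steps can obtain from job $i$ when it is unfinished after $t$ steps. If $t$ is a light step, then
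\[
\varphi_i(t-1)\ge v_ih_{i,t}-\lambda+(1-h_{i,t})\varphi_i(t),
\qquad 0\le\varphi_i(t)\le\min(v_i,\delta).
\]
The upper bound holds because $\Pr[\ell_i\le a\mid\ell_i>t]\le f_i(a)$ for every $a$.

Let $Z_i$ be the sum of $\varphi_i(t)\left(\mathbf{1}[\ell_i>t]-(1-h_{i,t})\right)$ over the light steps that job $i$ takes. Summing the first inequality over these steps, and then over $i\notin H$, gives
\begin{equation}
\label{eq:price}
\sum_{i\notin H}R_i\le\lambda\tau+\sum_i\varphi_i(0)+\sum_{i\notin H}Z_i .
\end{equation}
The terms of the sums $Z_i$ are martingale differences, with conditional variance at most $\delta v_ih_{i,t}$. Hence $\E(\sum_iZ_i)^2=\E\sum_iZ_i^2\le\delta$. Since $|H|\le k$, the Cauchy--Schwarz inequality gives
\[
\E\Big(\sum_{i\notin H}Z_i\Big)^2\le2(1+k)\delta\le4\epsilon^3 .
\]

Choose at most $3/\epsilon$ points of $[0,D]$: the point $D$, and the first points at which $G$ reaches each multiple of $\epsilon$. By linear programming duality, each chosen point $c$ has a price $\lambda$ with $G(c)=\lambda c+\sum_i\varphi_i(0)$. Apply~(\ref{eq:price}) with the price of the least chosen point $c\ge\tau$. The first two terms on its right side sum to at most $G(c)\le G(\tau)+\epsilon$. The maximum of the last term over all chosen prices has expectation at most $\sqrt{(3/\epsilon)\cdot4\epsilon^3}\le4\epsilon$.

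The light steps thus contribute at most $\E G(\tau)+5\epsilon+2k\delta\le\E G(\tau)+6\epsilon$. Stopping lost at most $\epsilon$, and the steps that are neither light nor heavy contribute at most $\epsilon$. By~(\ref{eq:simulate}), $X(\delta,k)\ge1-8\epsilon$.
\end{proof}

\end{document}
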